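\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\A{\mathcal A}
\newcommand\eps{\varepsilon}
\newcommand\supp{\operatorname{supp}}
\newcommand\dist{\operatorname{dist}}
\newcommand\dv{\operatorname{div}}

\begin{document}

\title[Dimension of $p$-harmonic measure]{Bourgain's theorem for $p$-harmonic measure\\ and the dimension of harmonic measure in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $1<p<n$, every $p$-harmonic measure in $\R^n$ is carried by a set of Hausdorff dimension at most $n-1+e^{-p}$. For harmonic measure in $\R^3$ the method gives the bound $2.0813$. We also estimate integral means of $p$-harmonic gradients in simply connected plane domains.
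\end{abstract}

\maketitle

\section{Introduction and statement of the results}

The dimension $\dim\mu$ of a measure is the least Hausdorff dimension of a Borel set carrying it. Jones and Wolff \cite{JW} proved that harmonic measure in the plane has dimension at most $1$. In $\R^n$, $n\ge3$, the dimension can exceed $n-1$ \cite{W}, but by Bourgain's theorem \cite{Bo} it is at most $n-b_n$ with $b_n>0$. Explicit constants were obtained in \cite{BG,ABG}, and the bound $n-2/3$ in \cite{Gap}. The best bounds known to us are due to Badger and Jain \cite{BJ}. They are $n-1+e^{-2}-\delta$, with an absolute $\delta>0$, and $2.083$ for $n=3$.

We study the same question for the $p$-Laplace equation
$$\dv\A(\nabla u)=0,\qquad \A(\xi)=|\xi|^{p-2}\xi ,$$
whose basic theory can be found in \cite{HKM}. Let $u\ge0$ be continuous in an open set $O\subset\R^n$ and $p$-harmonic in $\{u>0\}$. Then $u$ is $p$-subharmonic and belongs to $W^{1,p}_{\rm loc}(O)$. The associated \emph{$p$-harmonic measure} $\mu$ lives on $\{u=0\}$ and is defined by
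\begin{equation}\label{mu}
\int\varphi\,d\mu=-\int\A(\nabla u)\cdot\nabla\varphi\,dx,\qquad \varphi\in C_c(O)\cap W^{1,p}(O).
\end{equation}
If $p=2$ and $u$ is the Green function of a regular domain, away from its pole, then $\mu$ is harmonic measure.

The dimension of $\mu$ was studied in \cite{BL,LNP} in the plane and in \cite{LNV,ALV} in space. For $p\ge n$ the upper bound $n-1$ is obtained in \cite{ALV}, under a thickness assumption when $p=n$. For $1<p<2$ the dimension can exceed $n-1$ \cite{LNV}. We know of no published bound smaller than $n$ for general open sets when $1<p<n$ and $p\ne2$. Our first theorem extends Bourgain's theorem to this whole range, with a gap that is uniform in both $n$ and $p$.

\begin{theorem}\label{T1}
Let $1<p<n$. Every $p$-harmonic measure in $\R^n$ satisfies
$$\dim\mu\le n-1+e^{-p}.$$
\end{theorem}

The case $p=2$ is contained in \cite{BJ}. In three dimensions we improve the bound stated there.

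\begin{theorem}\label{T2}
The harmonic measure $\omega$ of every domain in $\R^3$ satisfies
$$\dim\omega\le 2+\frac{9}{40\log 20-9}<2.0813 .$$
\end{theorem}

We do not claim that either constant is optimal.

In the plane one can say more. Let $\Omega\subset\R^2$ be bounded and simply connected, let $z_0\in\Omega$, and let $D=B(z_0,\frac12\dist(z_0,\partial\Omega))$. The $p$-capacitary function of $\Omega$ is continuous, $p$-harmonic in $\Omega\setminus\overline D$, equal to $1$ on $\overline D$, and equal to $0$ outside $\Omega$.

\begin{theorem}\label{T3}
Let $1<p<\infty$ and let $u$ be the $p$-capacitary function of $\Omega$. Assume that $2-2p<t<2$ and $t(t+p-2)>0$. Then
$$\int_{\{0<u<1/2\}}u^{\beta-1}|\nabla u|^{2-t}\,dx<\infty\quad\text{for}\quad
\beta>\beta_p(t)=\frac{t(t+p-2)}{4(p-1)-(p-2)t}.$$
In particular $|\nabla u|^s$ is integrable near $\partial\Omega$ for $0<s<2p$.
\end{theorem}

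For $p=2$, Koebe's theorem turns this into the bound $t^2/4$, $|t|<2$, for the integral means spectrum of bounded univalent functions. This is the upper bound conjectured by Kraetzer \cite{Kr}, and for $t=1$ by Carleson and Jones \cite{CJ}; compare the value $0.46$ obtained for $t=1$ in \cite{HS}. The limit $t\to-2$ is Brennan's conjecture \cite{Br}. We recall that a 2026 preprint of OpenAI proves that conjecture by a count of critical points, which is the device of Section 7. We could not consult it, nor determine whether $t>0$ has since been treated. We therefore claim priority neither for this device nor for the case $p=2$ of Theorem \ref{T3}.

The proofs of Theorems \ref{T1} and \ref{T2} bear some resemblance to an argument of Dziuba\'nski \cite{D}, who extended the subharmonicity theorem of Stein and Weiss \cite{SW} to systems whose Jacobi matrix $M$ is not trace free. He collects the values of the system along the orbit of a group and reduces everything to a pointwise matrix inequality, in which the gap $\|M\|_{\rm HS}^2-\|M\|^2$ and further nonnegative terms absorb the errors. We use the rotations about a point and take the maximum of $u$ over an orbit of radius $r$. The quantity $Q$ below is a version at radius $r$ of that gap for the Hessian of $u$, and Lemma \ref{key}, like the key lemma of \cite{D}, is a pointwise inequality. The sharp Stein--Weiss inequality enters in Theorem \ref{T2}.

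Maxima over balls are a familiar tool in free boundary problems \cite{Ca}, and integration along normal segments is that of Heintze and Karcher \cite{HK}. Flux and normalized curvatures of level sets also appear in \cite{BJ}. We know that paper only through its abstract. Its constant guided our choice of weight, and the arguments may overlap.

\section{Maxima over balls}

Throughout, $\lambda=p-1$. For $k\in\R^{n-1}$ put
$$h=\sum_i k_i,\qquad J(\eta)=\prod_i(1+\eta k_i),\qquad Q(\eta)=\sum_i\frac{k_i^2}{1+\eta k_i}.$$
The product $JQ$ is a polynomial. As long as all $1+\eta k_i\ge0$, we have
\begin{equation}\label{J}
0\le J\le e^{h\eta},\qquad JQ\ge0,\qquad J'=hJ-\eta JQ .
\end{equation}

Fix $\chi\in C^1_c(O)$ with $0\le\chi\le1$, a radius $0<R<\frac14\dist(\supp\chi,\partial O)$, and $0<\eps<\frac12$. Set
$$\ell=\log\frac1\eps,\qquad v=u+\eps,\qquad U(x,r)=\max_{\overline B(x,r)}u,\qquad V=U+\eps .$$
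Let $Y$ be the set of points within distance $R$ of $\supp\chi$ at which $u>0$ and $\nabla u\neq0$. The function $u$ is smooth near $Y$. On $Y$ define
$$\nu=\frac{\nabla u}{|\nabla u|},\qquad \rho=\frac{v}{|\nabla u|},\qquad P=\frac{|\nabla u|^p}{v},\qquad x_r(y)=y-r\nu(y).$$
Let $k_i$ be the eigenvalues of the form $-\rho\nabla^2u/|\nabla u|$ on $\nu^\perp$. The $p$-Laplace equation reads
\begin{equation}\label{eq}
\rho\,u_{\nu\nu}/|\nabla u|=h/\lambda .
\end{equation}
We always write $\eta=r/\rho$. The numbers $\eta k_i$ do not depend on $\eps$, and the Jacobian of $x_r$ is $J(\eta)$.

Let $\tau(y)$ be the largest $r\le R$ such that $u\le u(y)$ on $B(x_r(y),r)$. These balls increase with $r$, and $\tau>0$ because the level set through $y$ is smooth. The second derivative test on the sphere gives $1+\eta k_i\ge0$ for $r\le\tau$.

\begin{lemma}\label{balls}
Let $0<r\le R$.

{\rm(a)} With $C$ independent of $r$ and $\eps$,
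$$\int_{\supp\chi}|\nabla V|^p\,dx\le C,\qquad \int_{\supp\chi}\frac{|\nabla V|^p}{V}\,dx\le C\ell .$$

{\rm(b)} For almost every $x\in\supp\chi$, either $u$ is constant on $B(x,r)$ and $\nabla V=0$, or $x=x_r(y)$ for exactly one $y\in Y$ with $\tau(y)\ge r$. In the second case
$$V=v(y),\qquad \nabla V=\nabla u(y),\qquad \partial_rV=|\nabla u(y)|,\qquad dx=J(\eta)\,dy .$$

{\rm(c)} On the set of $(x,r)$ for which $u$ is not constant on $B(x,r)$, the function $V$ is locally semiconvex, and $\partial_r^2V\ge u_{\nu\nu}(y)$ almost everywhere.
\end{lemma}

\begin{proof}
The function $V(\cdot,r)$ is continuous and is a supremum of translates of $v$, so it is $p$-subharmonic. The first bound in (a) is Caccioppoli's inequality. The second follows on testing with $\zeta\log(V/\eps)\ge0$, where $\zeta$ is a cutoff function.

On the set where $u$ is constant on $B(x,r)$ we have $V=v$, and so $\nabla V=\nabla v=0$ almost everywhere. Suppose that $u$ is not constant on $B(x,r)$. By the strong maximum principle and Hopf's lemma, every maximum point $y$ lies on the sphere and $\nabla u(y)\ne0$. Hence the maximum points are exactly the $y\in Y$ with $x_r(y)=x$ and $\tau(y)\ge r$.

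Near such a pair $(x,r)$, the function $V$ is the maximum of functions $v(x+re)$, $|e|=1$, with uniformly bounded second derivatives. Thus it is semiconvex. The function with $e=\nu(y)$ touches $V$ from below at $(x,r)$. At a point of differentiability in $x$ this gives $\nabla V=\nabla u(y)$, which determines $y$. It also gives the assertions on $\partial_rV$ and $\partial_r^2V$. The change of variables is the area formula.
\end{proof}

The next proposition converts growth of $u$ into density of $\mu$. It is proved in the appendix.

\begin{proposition}\label{growth}
Let $1<p<n$, $\gamma>0$ and $u(x)=0$. If $\mu(B(x,r))=O(r^{n-p+\lambda\gamma})$ as $r\to0$, then $U(x,r)=O(r^\gamma)$.
\end{proposition}

\section{Key lemma}

By a \emph{weight} we mean a positive, continuous, piecewise $C^1$ function $\psi$ on $[0,\infty)$ such that
$$|\psi'(\eta)|\le C(1+\eta)^{-2},\qquad \lambda\psi+\eta\psi'\ge0 .$$
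For $k\in\R^{n-1}$, $T>0$ and $0\le s\le T$, with all $1+Tk_i\ge0$, put
\begin{equation}\label{Gamma}
\Gamma_\psi(s,T)=\frac{\psi(T)J(T)}{T}+\int_s^TJ\Big[\psi Q+\Big(\frac h\lambda-1\Big)\psi'\Big]\,d\eta .
\end{equation}
We call $\psi$ \emph{admissible} if $\Gamma_\psi(0,T)\ge1$ for all such $k$ and $T$.

\begin{lemma}\label{key}
{\rm(a)} The function $\psi(\eta)=e^{-\lambda\eta}+e^{-p}/\lambda$ is an admissible weight.

{\rm(b)} If $n=3$ and $p=2$, there are admissible weights with $\psi(0)$ arbitrarily close to $1+9/(40\log20-9)$.
\end{lemma}

\begin{proof}
(a) The function $W(\eta)=(1-\eta)e^{-\lambda\eta}+e^{-p}/\lambda$ has minimum $0$, attained at $\eta=p/\lambda$. Also $\lambda\psi+\eta\psi'=\lambda W$, so $\psi$ is a weight. By \eqref{J},
$$(e^{-\lambda\eta}J)'=e^{-\lambda\eta}\big[(h-\lambda)J-\eta JQ\big].$$
Inserting this in \eqref{Gamma} gives
$$\Gamma_\psi(0,T)=1+\frac{W(T)J(T)}T+\int_0^TWJQ\,d\eta\ge1 .$$

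(b) Fix a small $b>0$. Let $\psi=N$ on $[0,\frac1{10}-b]$, let $\psi=1/\eta$ on $[\frac1{10},\infty)$, and interpolate linearly. The constant $N$ is determined by $\int_0^2\psi=N$. Put
$$\sigma=\frac1{10}-\int_0^{1/10}\eta\psi\,d\eta,\qquad \theta=7-2N-2\sigma .$$
As $b\to0$,
\begin{equation}\label{lim}
N\to\tfrac{10}9\log20=3.32859\ldots,\qquad \sigma\to0.08335\ldots,\qquad\theta\to0.17610\ldots.
\end{equation}
Clearly $\psi$ is a weight. We show that $\Gamma(T)=\Gamma_\psi(0,T)\ge N-\frac14$ for small $b$. Then $\psi/(N-\frac14)$ is admissible, and its value at $0$ is $1+1/(4N-1)$, as required.

Write $K=k_1k_2$. Then $J=1+h\eta+K\eta^2$ and $JQ=h^2-2K+hK\eta$. The Stein--Weiss inequality takes the form
\begin{equation}\label{SW}
k_1^2+k_2^2\ge h^2/2,\qquad\text{that is,}\qquad 4K\le h^2 .
\end{equation}

\emph{The range $T\le\frac1{10}$.} Put $z=hT\ge-2$. For the constant weight $1$,
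$$T\,\Gamma_1(0,T)=1+z+z^2+(z/2-1)KT^2 .$$
If $z\le2$, then by \eqref{SW} this is at least $1+z+\frac34z^2+\frac18z^3\ge\frac12$. If $z>2$, the same bound $\frac12$ follows from $KT^2\ge-1-z$. Since $\psi\ge N$ and $\psi'\geq0$ on $[0,T]$, we obtain
$$\Gamma(T)\ge5N+\int_0^T\psi'(\eta)\Big[\frac{J(T)}T+(h-1)J(\eta)\Big]d\eta .$$
The integral is nonnegative if $h\ge1$ or $T\le\frac1{10}-b$. Otherwise $k$ stays in a fixed compact set, and on the support of $\psi'$ the bracket equals $10J(T)(z+0.9)+O(b)$. Since $0\le J(T)\le(1+z/2)^2$, this is at least $-10\cdot1.1^3/27+O(b)>-\frac12$. As $\int_0^T\psi'<7$, we get $\Gamma(T)>N$.

\emph{The range $T\ge\frac1{10}$.} Put $L=\log(2/T)$. Then $\int_0^T\psi=N-L$ and $\int_0^T\eta\psi=T-\sigma$. Integrating by parts in \eqref{Gamma}, we find
\begin{equation}\label{DD}
\Gamma(T)-N+\tfrac14=\frac{J(T)}T\Big(\frac1T+h-1\Big)-hL-2K(N-L)+K(2-h)(T-\sigma)+\tfrac14 .
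\end{equation}
The derivative in $T$ is $J(T)(T-2)/T^3$. So it suffices to consider $T=2$, and $T<2$ with $J(T)=0$.

At $T=2$ the expression \eqref{DD} equals
$$(h^2-4K)+K(\theta+\sigma h),$$
where $k_i\ge-\frac12$ and $h\ge-1$. If $K\ge0$, it is nonnegative by \eqref{SW} and $\theta>\sigma$. If $K<0$, it is at least $h^2+|K|(3-\sigma h)$. This is nonnegative for $h\le1$, and also for $h>1$, since then $|K|\le h$.

Finally let $\frac1{10}\le T\le2$, $k_1=-1/T$ and $k_2=(w-1)/T$, with $w\ge0$. Multiplied by $T^2$, the expression \eqref{DD} becomes
\begin{align*}
S&=(1-w)(2-w)(1-\sigma/T)+(2-w)TL+(1-w)(2L+2T+\theta-7)+T^2/4\\
&=:A_2w^2-A_1w+A_0 .
\end{align*}
We have
$$(T\partial_T)^2S=-(1-w)(2-w)\sigma/T+(2-w)TL-2T+T^2\le1 .$$
Indeed, for $w\ge1$ the middle expression is at most $\sigma/(4T)+TL<0.21+2/e$. For $w\le1$ it is at most $2TL-2T+T^2$. The latter is bounded by $2TL-T\le4e^{-3/2}$ if $T\le1$, and by $(2-T)^2$ if $T\ge1$.

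Hence, for fixed $w$ and $T\in[T_0,T_1]$, the value of $S$ is at least the smaller endpoint value minus $\frac18\log^2(T_1/T_0)$. With the limiting constants \eqref{lim}, the coefficients to three decimals are as follows.
$$
\begin{array}{c|ccccccc}
T&0.1&0.2&0.4&0.6&0.8&1.2&2\\\hline
A_2&.166&.583&.792&.861&.896&.931&.958\\
A_1&.166&.391&.214&.090&.029&.002&.051\\
A_0&.302&.279&.106&.041&.026&.045&.093\\
A_0-A_1^2/(4A_2)>&.25&.21&.09&.038&.025&.044&.09
\end{array}
$$
The last row bounds $S$ from below and remains valid for small $b$. On the six intervals, $\frac18\log^2(T_1/T_0)$ is less than $.061$, $.061$, $.021$, $.011$, $.021$ and $.033$ respectively. Thus $S>0$.
\end{proof}

\section{Growth at typical boundary points}

\begin{proposition}\label{main}
Let $\psi$ be admissible and let $\gamma>\psi(0)$. Then
$$\limsup_{r\to0}r^{-\gamma}U(x,r)=\infty\qquad\text{for $\mu$-almost every }x .$$
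\end{proposition}

\begin{proof}
Adding a small positive constant to $\psi$ preserves admissibility, because $\Gamma_1\ge0$. So we may assume that $\lambda\psi+\eta\psi'$ is bounded below by a positive constant.

Suppose that the conclusion fails. Then there is a compact set $F$ with $\mu(F)>0$ on which $U(x,r)=O(r^\gamma)$ uniformly. Fix a small $\delta>0$. Choose $\chi$ as in Section 2, equal to $1$ on $F$, so that
$$\mu(F)\ge(1-\delta)m,\qquad m=\int\chi\,d\mu .$$
Fix a small $R$. The symbols $o$ and $O$ below refer to $\eps\to0$ with $\chi$, $R$ and $\delta$ fixed. Testing \eqref{mu} with $\varphi\log v$, $\varphi\in C_c^1(O)$, gives
\begin{equation}\label{weak}
\ell^{-1}\int\varphi\,\frac{|\nabla u|^p}{v}\,dx\longrightarrow\int\varphi\,d\mu .
\end{equation}
Here the term containing $\nabla\varphi$ tends to $0$ by dominated convergence, since $\ell^{-1}\log v$ is locally bounded and tends to $0$ where $u>0$. By positivity, \eqref{weak} extends to $\varphi\in C_c(O)$.

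\smallskip
\emph{Step 1: an integral inequality.}
Let $\Phi(x,r)=0$ if $u$ is constant on $B(x,r)$. Otherwise put
$$\Phi(x,r)=\frac{(\partial_rV)^{\lambda}}{r}\,\psi\Big(\frac{r\,\partial_rV}{V}\Big).$$
This is a nondecreasing function of $\partial_rV$. By semiconvexity, on the set in Lemma \ref{balls}(c) the function $\Phi(x,\cdot)$ is locally a nondecreasing function plus a linear one. Almost everywhere there, $r\partial_rV/V=\eta$ and
$$\partial_r\Phi=\frac{(\partial_rV)^\lambda}{r^2}\Big[-\psi+\eta(1-\eta)\psi'+(\lambda\psi+\eta\psi')\frac{r\,\partial_r^2V}{\partial_rV}\Big].$$
Lemma \ref{balls} and \eqref{eq} now give $\partial_r\Phi\ge P\,\Xi/\rho$, where the right side is evaluated at $y$ and
$$\eta^2\,\Xi=-\psi+\eta(1-\eta)\psi'+(\lambda\psi+\eta\psi')\,h\eta/\lambda .$$
There is $M>0$, depending only on $\psi$ and $p$, such that $\Xi\ge0$ for $h\eta\ge M$. For $h\eta\le M$, the product $\eta^2J|\Xi|$ is bounded by \eqref{J}. So the negative parts of the next integrands are integrable.

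Let $0<r_0<R$ and $\eta_0=r_0/\rho$, and write $\chi_\eta=\chi(y-\rho\eta\nu)$. Integrate over $r\in(r_0,R)$, using $\Phi\ge0$ at the radius where $u$ ceases to be constant. Then integrate against $\chi\,dx$ and change variables. By Lemma \ref{balls},
$$\int_{\{\tau\ge r_0\}}P\Big[\chi_{\eta_0}\frac{\psi(\eta_0) J(\eta_0)}{\eta_0}+\int_{\eta_0}^{\tau/\rho}\chi_\eta J\,\Xi\,d\eta\Big]dy\le\int\chi\,\Phi(x,R)\,dx\le C_R,$$
with $C_R$ independent of $r_0$ and $\eps$.

We may lower the upper limit to $T=\tau_1/\rho$, for any measurable $\tau_1\in[r_0,\tau]$ such that $\Xi\ge0$ when $\tau_1<r<\tau$. By \eqref{J},
$$J\,\Xi=(\psi J/\eta)'+J\big[\psi Q+(h/\lambda-1)\psi'\big].$$
An integration by parts therefore yields
\begin{equation}\label{basic}
\int_{\{\tau\ge r_0\}}P\,\Gamma^\chi\,dy\le C_R-\int_{r_0}^R\frac{dr}r\int_{\{\tau_1>r\}}\psi J\,\A(\nabla u)\cdot\nabla\chi(x_r)\,dy,
\end{equation}
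where
$$\Gamma^\chi=\chi_T\frac{\psi(T)J(T)}T+\int_{\eta_0}^T\chi_\eta J\big[\psi Q+(h/\lambda-1)\psi'\big]d\eta .$$
Admissibility has not been used, so \eqref{basic} also holds for the weight $1$.

\smallskip
\emph{Step 2: choice of the radius.}
Let $r_\eps=\eps^{1/\gamma}$. Apply \eqref{basic} with the weight $1$, with $\tau_1=\tau$, and with lower limit $r_\eps/\ell$. The inner integral on the right is bounded by $\int|\nabla V|^\lambda|\nabla\chi|\,dx=O(1)$. Hence
$$\int_{r_\eps/\ell}^{r_\eps}\frac{dr}r\int_{\{\tau\ge r\}}\chi(x_r)\,P\,\eta JQ\,dy=O(\ell).$$
Moreover, $|\nabla V|=\partial_rV$ almost everywhere and $\int_0^R V^{-2}\partial_rV\,dr\le1/v$. By \eqref{weak},
$$\int_{r_\eps/\ell}^{r_\eps}\frac{dr}r\int\chi\,\frac{r|\nabla V|}{V}\,\frac{|\nabla u|^p}{V}\,dx=O(\ell).$$
The interval has logarithmic length $\log\ell\to\infty$. So we can fix $r_0\in[r_\eps/\ell,r_\eps]$ at which
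\begin{equation}\label{choice}
\int_{\{\tau\ge r_0\}}\chi(x_{r_0})\,P\,\eta_0(JQ)(\eta_0)\,dy+\int\chi\,\frac{r_0|\nabla V|}{V}\,\frac{|\nabla u|^p}{V}\,dx=o(\ell).
\end{equation}
From now on $V=V(\cdot,r_0)$. Note that $\log(1/r_0)=(1/\gamma+o(1))\ell$.

\smallskip
\emph{Step 3: most points are nearly flat at scale $r_0$.}
Let
$$E=\{y\in Y:\ \tau\ge r_0,\ \ \eta_0\le\delta,\ \ \eta_0Q(\eta_0)\le\delta\}.$$
In the rest of the proof, $C$ depends only on $n$, $p$ and $\psi$. On $E$ we have $(\eta_0k_i)^2\le\delta^2(1+\eta_0k_i)$, and so $|\eta_0k_i|\le2\delta$. It follows that
\begin{equation}\label{flat}
J(\eta_0)\le1+C\delta,\qquad \int_0^{\eta_0}J\,\big|\psi Q+(h/\lambda-1)\psi'\big|\,d\eta\le C\delta\qquad\text{on }E .
\end{equation}

Put $Z=\A(\nabla u)\cdot\nabla V/V$ and test \eqref{mu} with $\chi\log V$. We have $V=O(\eps)$ on $F$ and $v\le V=O(1)$ on $\supp\chi$. The term with $\nabla\chi$ is $o(\ell)$, as in \eqref{weak}. Thus
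$$\int\chi Z\,dx\ge(\mu(F)-o(1))\,\ell .$$
Let $G=\{x: r_0|\nabla V|\le\delta V\}$. H\"older's inequality, \eqref{choice} and Lemma \ref{balls}(a) show that the complement of $G$ contributes $o(\ell)$. On $G$ we use H\"older's inequality together with $\int\chi|\nabla u|^p/V\le(m+o(1))\ell$. This gives
$$\int_G\chi\,\frac{|\nabla V|^p}V\,dx\ge\big((1-\delta)^pm-o(1)\big)\ell .$$
By Lemma \ref{balls}(b), the left side is the integral of $\chi(x_{r_0})PJ(\eta_0)$ over $\{\tau\ge r_0,\ \eta_0\le\delta\}$. By \eqref{choice}, the part of this set outside $E$ contributes $o(\ell)$. Let $\chi^+(y)$ and $\chi^-(y)$ be the maximum and the minimum of $\chi$ on $\overline B(y,R)$. Then \eqref{flat} gives
\begin{equation}\label{most}
\int_E\chi^+P\,dy\ge\big((1-C\delta)m-o(1)\big)\ell .
\end{equation}

\smallskip
\emph{Step 4: conclusion.}
Let $\tau_*=\min(\tau,M\rho/h)$ if $h>0$, and $\tau_*=\tau$ otherwise. This function is positive and independent of $\eps$. Apply \eqref{basic} with $\psi$ and $\tau_1=\max(r_0,\tau_*)$.

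For $r>r_0$, the inner integral on the right is taken over $\{\tau_*>r\}$, where $J\le e^M$. As $r\to0$, we have $J\to1$ and $\eta\le r|\nabla u|/u\to0$ at every point of $Y$. By dominated convergence and \eqref{mu}, that integral tends to $-\psi(0)m$, uniformly in $\eps$. So the right side of \eqref{basic} equals
$$\big(\psi(0)m/\gamma+o(1)\big)\ell .$$

On the left side, either $T=\eta_0$ or $hT\le M$. Since $J\le e^{h\eta}$ and $\psi'$ is bounded and integrable,
$$\int_{\eta_0}^TJ\,|h/\lambda-1|\,|\psi'|\,d\eta\le C .$$
The other terms of $\Gamma^\chi$ are nonnegative. Therefore
$$\Gamma^\chi\ge\chi^-\,\Gamma_\psi(\eta_0,T)-C(\chi^+-\chi^-),\qquad \Gamma_\psi(\eta_0,T)\ge-C .$$
On $E$, admissibility and \eqref{flat} give the better bound $\Gamma_\psi(\eta_0,T)\ge1-C\delta$. By \eqref{weak} and \eqref{most}, the integral of $\chi^-P/\ell$ over $Y\setminus E$ is at most $C\delta m+\int(\chi^+-\chi^-)\,d\mu+o(1)$. Dividing \eqref{basic} by $\ell$ and letting $\eps\to0$, we obtain
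$$(1-C\delta)m-C\int(\chi^+-\chi^-)\,d\mu\le\psi(0)m/\gamma .$$
Let $R\to0$, divide by $m$, and let $\delta\to0$. This gives $\gamma\le\psi(0)$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T1}}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $\psi$ be admissible, let $\gamma>\psi(0)$, and put $s=n-p+\lambda\gamma$. By Propositions \ref{main} and \ref{growth}, the measure $\mu$ is carried by the set where $\limsup_{r\to0}r^{-s}\mu(B(x,r))=\infty$. By Vitali's covering lemma, this set has $s$-dimensional Hausdorff measure zero. Hence
\begin{equation}\label{dim}
\dim\mu\le n-p+(p-1)\psi(0).
\end{equation}
For the weight in Lemma \ref{key}(a), the right side is $n-1+e^{-p}$.
\end{proof}

\section{Proof of Theorem \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T2}]
For a domain whose finite boundary points are regular, apply \eqref{dim} and Lemma \ref{key}(b) to the Green function, extended by zero.

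Suppose that the bound fails for a general domain $\Omega$. Then there are $s$ larger than the asserted bound and a compact $F\subset\partial\Omega$ such that $\omega(F)>0$ and $\omega(F\cap B(x,r))\le Cr^s$ for all $x$ and $r$. In particular $\omega|_F$ has bounded Newtonian potential, so it is dominated by a multiple of capacity.

Ancona's theorem \cite{An} states that a nonpolar compact set $F$ contains compact sets $F'$, not thin at any of their points, with $\operatorname{cap}(F\setminus F')$ arbitrarily small. We can thus choose one with $\omega(F')>0$. The component of $\R^3\setminus F'$ containing $\Omega$ is regular, and by the maximum principle its harmonic measure dominates $\omega|_{F'}$. So $\omega|_{F'}$ is carried by a set of dimension less than $s$. Such a set is null for $\omega|_F$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T3}}

\begin{proof}[Proof of Theorem \ref{T3}]
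In the given range of $t$, the denominator $q=4\lambda-(p-2)t$ is positive, and
$$\beta_p(t)=t-1+\lambda(2-t)^2/q=1-(2-t)(t+2\lambda)/q .$$
So we may assume that $0<\beta_p(t)<\beta\le1$. Then
$$A=\beta+1-t>0,\qquad T=(2-t)/A\ge1 .$$

Let $d$ denote the distance to $\partial\Omega$. Lewis, Nystr\"om and Poggi-Corradini \cite{LNP} proved that $c^{-1}u/d\le|\nabla u|\le c\,u/d$ near $\partial\Omega$. By Harnack's inequality and interior estimates, $u$ is smooth there and $|\nabla^2u|\le Cu/d^2$. Fix $d_0$ so small that these facts hold in $\Omega\cap\{d<4d_0\}$ and that this set misses $\overline D$.

In this section $v=u-\eps$, with $\eps>0$ small, and constants do not depend on $\eps$. Define $\nu$, $\rho$ and $h$ from $v$ as in Section 2. Let $e$ be a unit tangent to the level curves, and put
$$a=h/\lambda,\qquad m=\rho\,u_{\nu e}/|\nabla u|,\qquad X(y)=y-T\rho\,\nu,\qquad w=v^A\rho^{t-2}=v^{\beta-1}|\nabla u|^{2-t}.$$
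On $\{v>0,\ d<3d_0\}$ the quantities $a$, $m$ and $\rho/d$ are bounded. We have
$$\partial_\nu\rho=1-a,\qquad\partial_e\rho=-m,\qquad\rho\,\partial_\nu\nu=me,\qquad\rho\,\partial_e\nu=-he .$$
The field $(me+h\nu)/\rho$ is locally the rotated gradient of the angle of $\nu$, so it is divergence free. Consequently
\begin{equation}\label{plane}
\begin{aligned}
\det DX&=(1-T+Ta)(1+Th)+T^2m^2,\\
\dv(w\rho\,\nu)&=w\,[\beta-(t+p-2)a],\\
\dv\big(w\rho\,(me+h\nu)\big)&=w\,[(\beta+1)h-t(ah+m^2)].
\end{aligned}
\end{equation}

Let $x$ be a regular value of $X$ with $d(x)<2d_0$ and $v(x)\ne0$, and put $\Lambda_x(y)=v(y)|y-x|^{-T}$. With $\iota(z)=z/|z|^2$, we have
$$\nabla\log\Lambda_x(y)=T\,[\iota(y-X(y))-\iota(y-x)]\qquad\text{where }v>0 .$$
Thus the critical points of $\Lambda_x$ in $\{v>0,\ d<3d_0\}$ are the solutions of $X(y)=x$. Since $\iota$ reverses orientation, the index of such a point is $-\operatorname{sgn}\det DX(y)$. The critical value is $\Lambda(y)=v\,(T\rho)^{-T}$.

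Let $s>s_0=d_0^{-T}$ be a regular value of $\Lambda_x$. The set $E=\{y:v(y)\ge s|y-x|^T\}$ is a compact subset of $\Omega\cap B(x,d_0)$ with smooth boundary. The interior of any Jordan curve in $E$ lies in $\Omega\cap B(x,d_0)$, where $v$ is $p$-harmonic. The function $|y-x|^T$ is convex, hence $p$-subharmonic, so by the comparison principle that interior lies in $E$. Therefore $E$ is a finite union of discs.

By the Poincar\'e--Hopf theorem, the indices of $\nabla\log\Lambda_x$ in each disc add up to $1$. The pole $x$, if it lies in $E$, has index $1$. It follows that
$$\sum_{X(y)=x,\ \Lambda(y)>s}\operatorname{sgn}\det DX(y)\le0 .$$
Integrate against $d(s^A)$ and then in $x$. Sard's theorem and the area formula give
$$\int(\Lambda^A-s_0^A)_+\det DX\,dy\le0,$$
the integral being taken over $\{v>0,\ d<3d_0,\ d\circ X<2d_0\}$.

For a small fixed $b>0$ and $\eps<b/2$, this region contains $\Sigma=\{\eps<u<b\}$, and $\Lambda$ is bounded on the rest of it. Moreover $\Lambda^A=T^{t-2}w$, the determinant is bounded, and $\Omega$ has finite area. Hence
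\begin{equation}\label{count}
\int_\Sigma w\det DX\,dy\le C .
\end{equation}

The integral $I=\int_\Sigma w$ is finite because $\beta>0$. The vector fields in \eqref{plane} vanish on $\{v=0\}$ and are bounded on $\{u=b\}$. The divergence theorem gives
$$\int_\Sigma wa=\frac{\beta I}{t+p-2}+O(1),\qquad \int_\Sigma w(ah+m^2)=\frac{\lambda(\beta+1)}t\int_\Sigma wa+O(1).$$
Using $1-T=(\beta-1)/A$ and $TA=2-t$, we conclude that
$$\int_\Sigma w\det DX=(1-T)I+T\Big(1+\frac{2\lambda}t\Big)\int_\Sigma wa+O(1)=\frac IA\Big(\frac\beta{\beta_p(t)}-1\Big)+O(1).$$
By \eqref{count}, $I$ is bounded independently of $\eps$, and Fatou's lemma proves the main assertion. For the last one, take $\beta=1$ and $t$ close to $2-2p$.
\end{proof}

\section{Appendix}

We use the following theorem of Kilpel\"ainen and Mal\'y \cite[Theorem 1.6]{KM}. If $1<p\le n$ and $f\ge0$ is $p$-superharmonic in $B(0,3)$ with Riesz measure $\mu_f$, then
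\begin{equation}\label{KM}
f(0)\le c\inf_{B(0,1)}f+c\int_0^2\Big(\frac{\mu_f(B(0,t))}{t^{n-p}}\Big)^{1/\lambda}\frac{dt}t,\qquad c=c(n,p).
\end{equation}

\begin{proof}[Proof of Proposition \ref{growth}]
Suppose that $r^{-\gamma}U(x,r)$ is unbounded on $(0,R]$. Choose $r_j\to0$ such that this function attains its maximum over $[r_j,R]$ at $r_j$ and these maxima tend to infinity. Put $u_j(z)=u(x+r_jz)/U(x,r_j)$, and let $\mu_j$ be the associated measure.

Fix a large $L$. Then $u_j(0)=0$ and $\sup_{B(0,1)}u_j=1$. For large $j$ we also have $u_j\le(2L)^\gamma$ on $B(0,2L)$, and
$$\mu_j(B(0,t))\le o(1)\,t^{n-p+\lambda\gamma},\qquad 0<t\le 2L .$$

Let $H_j\ge u_j$ be the $p$-harmonic function in $B(0,L)$ with the boundary values of $u_j$. By Caccioppoli's inequality and the minimizing property of $H_j$, both gradients are bounded in $L^p(B(0,L))$. Furthermore,
$$\int_{B(0,L)}\big(\A(\nabla H_j)-\A(\nabla u_j)\big)\cdot\nabla(H_j-u_j)\,dz=\int_{B(0,L)}(H_j-u_j)\,d\mu_j\to0 .$$
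The standard monotonicity inequalities for $\A$ give $H_j-u_j\to0$ in $W^{1,p}_0(B(0,L))$. Thus $\inf_{B(0,1)}H_j\le1+o(1)$. By Harnack's inequality and the interior H\"older estimate,
$$M_j:=\sup_{B(0,3)}u_j\le\sup_{B(0,3)}H_j\le1+CL^{-\alpha}+o(1),$$
where $C$ and $\alpha>0$ depend only on $n$ and $p$. Applying \eqref{KM} to $f=M_j-u_j$, we get
$$1\le M_j\le c\,(M_j-1)+o(1)\le cCL^{-\alpha}+o(1).$$
This is impossible for large $L$.
\end{proof}

\end{document}
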